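\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\res}{\operatorname{res}}

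\begin{document}

\title[Stable Map Spaces and Elliptic Calogero--Moser Systems]{Stable Map Spaces and Elliptic Calogero--Moser Systems with Arbitrary Couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X=G/P_J$ be a flag variety of a Kac--Moody group, with base point $o$, and let $R$ be the root system dual to that of $G$. The degree $\beta$ maps
\begin{equation}\label{maps}
f:\BP^1\rightarrow X,\qquad f(\infty)=o
\end{equation}
form an open subset of a space of stable maps $\CK_\beta$. The maximal torus $T\subset G$ and the rotations $\BC^*$ of $\BP^1$ act on this space, with equivariant parameters $a$ and $x$. In $K$-theory, the tangent bundle of the space of maps \eqref{maps} is a sum of classes $\CE_O$, one for each Weyl group orbit $O\subset R$, and these classes extend to $\CK_\beta$. We give each orbit its own mass, and consider the generating function of Chern polynomials
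\begin{equation}\label{intro Z}
Z_J=\sum_\beta e^{-\beta}\int_{\CK_\beta}\prod_O c(\CE_O,-k_Ox)
\end{equation}
The precise definition, which also covers non-reduced $R$, is in Section~\ref{stable maps}. \\

For the complete flag variety of $SL_n$, the maps \eqref{maps} also form an open subset of a Laumon space. Proving a conjecture of Braverman \cite{B2}, Negu\c t \cite{Ne1} showed that the generating function of the Chern polynomials of Laumon spaces is
\begin{equation}\label{negut}
Z(m)=Y_{a/x}\cdot e^{-a/x}\cdot\prod_{\alpha\in R^+}(1-e^{-\alpha})^{-m-1}
\end{equation}
where $Y_{a/x}$ is the Calogero--Sutherland eigenfunction with highest term $e^{a/x}$. The affine type $A$ case is in \cite{Ne2} (see also \cite{Nek}), and deformations to $K$-theory and to the elliptic genus in type $A$ are in \cite{BFS,Kor}. Outside type $A$, the closest results are the computations of the quantum cohomology of $T^*(G/P)$ by Braverman, Maulik and Okounkov \cite{BMO} and by Su \cite{Su}. They concern finite reduced root systems with one coupling constant, and essentially contain that case of what follows. \\

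We extend \eqref{negut} to every finite or affine root system, reduced or not, with all coupling constants independent:
\begin{equation}\label{main}
Z_\emptyset=Y_{a/x}\cdot e^{-a/x}\cdot\prod_{\alpha\in R^+}(1-e^{-\alpha})^{-k_\alpha}\cdot\exp\Big(-\sum_{l\geq1}\frac{x\,U_l\,e^{-l\delta}}{2l\,(a,\delta)}\Big)
\end{equation}
The last factor is present only in affine type, and the $U_l$ are explicit quadratic forms in $k$. In affine type $Y_{a/x}$ solves the non-stationary elliptic Calogero--Moser equation of $R$. This includes the twisted systems with unequal couplings and the Inozemtsev system with five couplings. We also compute $Z_J$ for every parabolic subgroup with finite Weyl group $W_J$: it is the restriction of the $W_J$-invariant eigenfunction to the fixed locus of $W_J$. \\

For the affine group of $Sp_{2n}$ we treat a second integrand. It describes the gauge theory with one antisymmetric and four fundamental hypermultiplets, in the presence of a surface defect. We prove that its generating function solves the \emph{quantum $n$-particle Calogero--Painlev\'e VI equation}, the algebraic form of the non-stationary Inozemtsev system (see \cite{T,MB}). Argyres, Chalykh and L\"u \cite{ACL} identified the Inozemtsev system as the Seiberg--Witten system of this theory, and matched the classical curves for $n\leq2$. Our theorem is a quantum counterpart of their statement for all $n$. For $n=1$, compare \cite{Nek,NT}. \\

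Finally, we show that the range of root systems cannot be enlarged. For every other indecomposable symmetrizable Cartan matrix, no prefactor independent of $a$ turns $e^{a/x}Z_\emptyset$ into an eigenfunction of a Schr\"odinger operator. \\

All our identities are identities of formal series, and the integrals are defined by localization. For $R=A_{n-1}$ and $k=m+1$, formulas \eqref{negut} and \eqref{main} together show that $Z_\emptyset$ is exactly the series $Z(m)$. We do not give a separate geometric proof of this equality, and we do not compare our $Sp_{2n}$ integrals with ADHM contour integrals. \\

The proof in \cite{Ne1} uses traces of $\mathfrak{sl}_n$-intertwiners. We instead characterize $Z_J$ by its poles in $x$, which is Givental's method \cite{G1,G2} (see also \cite{Br}). The main work is to show that the eigenfunction has the same poles. We do this one simple root at a time, using difference operators in the spectral variable. The link between such operators and conditions along root hyperplanes goes back to Chalykh \cite{Cha}. \\

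Section~\ref{basic} introduces the hamiltonians, and Section~\ref{stable maps} the spaces $\CK_\beta$. Section~\ref{recursion} gives three properties which determine $Z_J$. In Section~\ref{operators} we build a series $\tZ_J$ out of the eigenfunction, and in Section~\ref{poles} we prove that it has the same three properties. Section~\ref{final} contains the Painlev\'e VI equation (Theorem~\ref{thm equal}), formula \eqref{main} and its parabolic version (Theorem~\ref{thm main}), the stationary limit (Corollary~\ref{stationary}) and the converse (Theorem~\ref{converse}).

\section{Basic Definitions}\label{basic}

\subsection{}\label{roots}

Fix an indecomposable symmetrizable generalized Cartan matrix with index set $I$, and a realization $\fh$ of it \cite{Ka}. The simple roots $\alpha_i\in\fh^*$ span a lattice $Q$ and a monoid $Q^+$. Let $W$ be the Weyl group, $R_0$ the set of real roots, and $(\cdot,\cdot)$ a nondegenerate invariant form on $\fh^*$ with $(\alpha_i,\alpha_i)>0$. We write
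$$\lambda_\alpha=2(\lambda,\alpha)/(\alpha,\alpha)$$
A \emph{root system} is a $W$-stable set $R_0\subset R\subset R_0\cup2R_0$ such that $\beta_\alpha\in\BZ$ for all $\beta\in Q$ and $\alpha\in R$. The multiplicities $k_\alpha=k_O$ are indeterminates, one for each orbit $O\subset R$. We put $k_\alpha=0$ for $\alpha\notin R$. \\

Except in Sections~\ref{stable maps}, \ref{recursion} and Theorem~\ref{converse}, the Cartan matrix is of finite or affine type. Then $(\beta,\beta)>0$ for all nonzero $\beta\in Q^+$, apart from the multiples of the primitive imaginary root $\delta$. In affine type we write $q=e^{-\delta}$ and $\kappa=(\lambda,\delta)$. \\

The letter $J$ denotes a subset of $I$ whose Weyl group $W_J$ is finite. It has a root lattice $Q_J$ and a root system $R_J=R\cap Q_J$. \emph{A $W_J$-stable subset of $Q^+$ has finitely many elements in each class of $Q/Q_J$}, since the longest element of $W_J$ sends $\beta+\sum_{j\in J}n_j\alpha_j$, with $n_j\geq0$, out of $Q^+$ once some $n_j$ is large.

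\subsection{}

Let $\partial_\xi e^\lambda=(\xi,\lambda)e^\lambda$ and $\Delta e^\lambda=(\lambda,\lambda)e^\lambda$. All functions are expanded in the $e^{-\beta}$ with $\beta\in Q^+$. The \emph{Calogero--Moser hamiltonian} of $R$ is
\begin{equation}\label{L}
L=\Delta-V,\qquad V=\sum_{\alpha\in R^+}\frac{k_\alpha(k_\alpha+2k_{2\alpha}-1)(\alpha,\alpha)}{(e^{\alpha/2}-e^{-\alpha/2})^2}
\end{equation}
and $Y_\lambda$ is its unique eigenfunction with highest term $e^\lambda$. In affine type $\Delta$ contains a first derivative in $q$, and $V$ is a sum of Weierstrass functions plus a function of $q$ (see \cite{EK,Che}). \\

We mostly work with the Heckman--Opdam form of $L$. Choose $\rho\in\fh^*$, linear in $k$, with $\rho_{\alpha_i}=k_{\alpha_i}+2k_{2\alpha_i}$, and put
\begin{equation}\label{H}
\CH=\Delta+2\partial_\rho+2\sum_{\alpha\in R^+}k_\alpha\frac{e^{-\alpha}}{1-e^{-\alpha}}\,\partial_\alpha
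\end{equation}
We call this \emph{case} (H).

\subsection{}

In \emph{case} (P), the space $\fh^*$ has a basis $\varepsilon_1,\dots,\varepsilon_n,\delta,\Lambda$, whose only nonzero products are $(\varepsilon_i,\varepsilon_i)=(\delta,\Lambda)=1$. The simple roots are
$$\alpha_0=\delta-\varepsilon_1,\qquad\alpha_i=\varepsilon_i-\varepsilon_{i+1}\quad(0<i<n),\qquad\alpha_n=\varepsilon_n$$
Thus $R_0$ consists of the short roots $\pm\varepsilon_i+l\delta$ and the long roots $\pm\varepsilon_i\pm\varepsilon_j+2l\delta$. We get $R$ by adding the doubles of the short roots. There are five parameters $k_0,\dots,k_4$. Put
$$u_i=e^{\varepsilon_i},\qquad D_i=\partial_{\varepsilon_i},\qquad g=\frac{(n-1)k_0}2,\qquad\rho=\frac{k_0}2\sum_i(n+1-2i)\varepsilon_i$$
$$M_i=(k_1+k_2)D_i-(k_1+g)(k_2+g)$$
$$N_i=(2\kappa-k_3-k_4)D_i-(k_3+g-\kappa)(k_4+g-\kappa)$$
Here we identify $\kappa$ with $\partial_\delta$, which acts on our series by that scalar. The \emph{Calogero--Painlev\'e VI hamiltonian} is
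\begin{multline}\label{P}
\CH=-2\kappa\,q\partial_q+\frac1{1-q}\sum_{i=1}^n\Big\{(1-u_i^{-1})(1-qu_i)\Big(D_i^2+k_0\sum_{j\neq i}\frac{u_i+u_j}{u_i-u_j}D_i\Big)\\+(u_i^{-1}-q)M_i+q(u_i-1)N_i\Big\}
\end{multline}
where $q\partial_q=-\partial_\Lambda$.

\subsection{}

In both cases $\CH=\Delta+2\partial_\rho+\sum_{\gamma>0}e^{-\gamma}P_\gamma$, where each $P_\gamma$ is a homogeneous quadratic polynomial in the derivatives and the parameters $k$. Put
$$\sE(\lambda)=(\lambda,\lambda)-(\rho,\rho),\qquad\ell_\beta(\lambda)=\sE(\lambda)-\sE(\lambda-\beta)=2(\lambda,\beta)-(\beta,\beta)$$
and let $H_\beta$ be the hyperplane $\ell_\beta=0$. There is a unique eigenfunction
$$\Psi_\lambda=e^{\lambda-\rho}\sum_{\beta\in Q^+}A_\beta(\lambda)e^{-\beta},\qquad A_0=1,\qquad\CH\Psi_\lambda=\sE(\lambda)\Psi_\lambda$$
Its coefficients are the rational functions given by
\begin{equation}\label{rec A}
\ell_\beta A_\beta=\sum_{\gamma>0}P_\gamma(\lambda-\rho-\beta+\gamma)\,A_{\beta-\gamma}
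\end{equation}
Discarding the terms whose degree is not in $Q_J$, we obtain from $\CH$ and $\Psi_\lambda$ an operator $\CH_J$ and its eigenfunction $\Phi^J_\lambda$.

\subsection{}

Each $\alpha\in R_0$ has one of three types, and a function $\cc_\alpha(\lambda)$ of $t=\lambda_\alpha$:
$$\text{I: }\frac{\Gamma(t)}{\Gamma(t+k_\alpha)},\qquad\text{II: }\frac{\Gamma(t)\,\Gamma(\frac{t+k_\alpha}2)}{\Gamma(t+k_\alpha)\,\Gamma(\frac{t+k_\alpha}2+k_{2\alpha})},\qquad\text{III: }\frac{\Gamma(t)}{\Gamma(\frac t2+k')\,\Gamma(\frac t2+k'')}$$
In case (H), the type is I if $2\alpha\notin R$ and II otherwise. In case (P), the long roots have type I with $k_\alpha=k_0$. The short roots have type III, with $(k',k'')=(k_1,k_2)$ on $W\alpha_n$ and $(k_3,k_4)$ on $W\alpha_0$. In type II we set $k'=k_\alpha/2+k_{2\alpha}$ and $k''=(k_\alpha+1)/2$. \\

For $\beta\in Q$, the ratio $\cc_\alpha(\lambda-\beta)/\cc_\alpha(\lambda)$ is a quotient of two products of equally many linear factors. We write
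$$\cc_J=\prod_{\alpha\in R_0^+\cap R_J}\cc_\alpha,\qquad\varphi^J_\lambda=\cc_J(\lambda)\,\Phi^J_\lambda$$
and abbreviate $J=\{i\}$ to $i$. \\

The series $\Phi^i_\lambda$ are classical. In case (P) we have
$$\CH_n=\Delta+2\partial_\rho-e^{-\alpha_n}(\partial_{\alpha_n}-g-k_1)(\partial_{\alpha_n}-g-k_2),\qquad(\rho,\alpha_n)=-g$$
The same formulas hold for $\CH_0$ with $\alpha_0,k_3,k_4$, and the other $\CH_i$ have the same form as in case (H). With $\alpha=\alpha_i$ and $z=e^{-\alpha}$, the series $e^{\rho-\lambda}\Phi^i_\lambda$ is therefore
$$\begin{array}{ll}
\text{I:}&{}_2F_1(k_\alpha,k_\alpha-t;1-t;z)\\[2pt]
\text{II:}&(1+z)^{t-2k'}\,{}_2F_1\big(k'-\frac t2,k''-\frac t2;1-t;\frac{4z}{(1+z)^2}\big)\\[2pt]
\text{III:}&{}_2F_1\big(k'-\frac t2,k''-\frac t2;1-t;z\big)
\end{array}$$
Put $\nu_i=\alpha_i/2$ in type I and $\nu_i=\alpha_i$ otherwise. Put $y_i=e^{\nu_i}+e^{-\nu_i}-2$ in types I and II, and $y_i=e^{\nu_i}-1$ in type III.

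\begin{lemma}\label{rank one}
\emph{(a)} With $\tau(\lambda)=\cc_i(\lambda)/\cc_i(\lambda+\nu_i)$, we have
$$y_i\varphi^i_\lambda=\tau(\lambda)(\varphi^i_{\lambda+\nu_i}-\varphi^i_\lambda)+\tau(s_i\lambda)(\varphi^i_{\lambda-\nu_i}-\varphi^i_\lambda)$$
\emph{(b)} For $r\geq1$, the difference $A_{r\alpha_i}(\lambda)-\cc_i(\lambda-r\alpha_i)/\cc_i(\lambda)$ is regular along $t=r$.
\end{lemma}

\begin{proof}
Let $t\in k_\alpha+\BN$ in type I and $t\in2k'+2\BN$ otherwise. Then the series terminates. Up to a factor common to all these $t$, it makes $\varphi^i_\lambda$ the Jacobi polynomial in $y_i$ with value $1$ at $y_i=0$, by the Chu--Vandermonde sum. For these $t$, (a) is the three-term recurrence of Jacobi polynomials. After division by $\cc_i(\lambda)$ all coefficients in (a) are rational in $t$, so (a) holds identically.

In type III, the two functions in (b) are
$$\frac{(k'-\frac t2)_r(k''-\frac t2)_r}{r!\,(1-t)_r}\qquad\text{and}\qquad\frac{(\frac t2+k'-r)_r(\frac t2+k''-r)_r}{(t-2r)_{2r}}$$
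which have the same residue at $t=r$. In type I the denominators are the same, and the numerators $(k_\alpha)_r(k_\alpha-t)_r$ and $(t+k_\alpha-2r)_{2r}$ agree at $t=r$. In type II both residues are $4^r$ times those of type III, the second one by the duplication formula for $\Gamma$.
\end{proof}

\section{Stable Map Spaces}\label{stable maps}

\subsection{}

Let $G$ be the simply connected Kac--Moody group with Cartan subalgebra $\fh^*$ and real roots $a\mapsto a_\alpha$, for $\alpha\in R_0$. Let $X=G/P_J$ be its flag variety, which in infinite type means Kashiwara's flag scheme. The real weights of $T_oX$ are the $-a_\alpha$ with $\alpha\in R_0^+\setminus R_J$. For each such $\alpha$ there is a $T$-stable rational curve $\Sigma_\alpha$ of class $\alpha\in Q/Q_J$, which joins $o$ to $s_\alpha o$. These are all the complete irreducible $T$-stable curves through $o$ (see \cite{Ku}). The corresponding data at $s_\alpha o$ are obtained by substituting $s_\alpha a$ for $a$. \\

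For $\alpha\in R$, let $L_\alpha$ be the line bundle on $G/B$ with weight $-a_\alpha$ at $o$. For an orbit $O\subset R$, the sum $E_O=\sum_{\alpha\in O^+\setminus R_J}L_\alpha$ is $W_J$-invariant, so it descends to $X$. In infinite type it is a formal sum, whose meaning is given in Section~\ref{edges}.

\subsection{}

Let $\CK_\beta$ be the stack of genus $0$ stable maps $C\rightarrow X\times\BP^1$ of degree $(\beta,1)$ such that exactly one point of $C$ lies over $\infty\in\BP^1$, and this point maps to $o$. Write $f:C\to X$ for the first component, and put
$$\CE_O=\chi(C,f^*E_O(-\infty))$$
The Chern polynomial $c(\CE,t)$ is the product of $w+t$ over the Chern roots $w$ of $\CE$. Our integrand in case (H) is
$$\Omega=\prod_{O\subset R_0}c(\CE_O,-k_Ox)\prod_{O\subset R_0,\ 2O\subset R}\frac{c\big(\CE_{2O},-(\frac{k_O}2+k_{2O})x\big)}{c\big(\CE_{2O},-\frac{k_O}2x\big)}$$
and in case (P) it is
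$$\Omega=c(\CE_{\text{long}},-k_0x)\prod_{s=1,2}c(\CE_{2W\alpha_n},-k_sx)\prod_{s=3,4}c(\CE_{2W\alpha_0},-k_sx)$$
In case (P), the maps \eqref{maps} are framed parabolic $Sp_{2n}$-bundles on $\BP^1\times\BP^1$ \cite{BFG}. The first factor of $\Omega$ comes from the antisymmetric representation, and the other four from the fundamental one. In both cases we define
$$Z_J=\sum_\beta e^{-\beta}\int_{\CK_\beta}\Omega$$
where $\beta$ runs over the image of $Q^+$ in $Q/Q_J$. \\

For $\beta\neq0$, the $\BC^*$-fixed locus of $\CK_\beta$ is the stack $\CF_\beta$ of one-pointed stable maps $(C,p,f)$ to $X$ with $f(p)=o$. Its normal weights are $x$ and $x-\psi$, where $\psi$ is the cotangent class at $p$ (see \cite{G1,B1}). Hence
\begin{equation}\label{Z}
Z_J=1+\sum_{\beta\neq0}e^{-\beta}\int_{\CF_\beta}\frac{\Omega}{x(x-\psi)}
\end{equation}
where now $\CE_O=\chi(C,f^*E_O(-p))$. From here on we write
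$$\lambda=a/x,\qquad k=\mu/x,\qquad\BF=\BC(a,\mu)$$
Then the class $\Omega$ in \eqref{Z} does not involve $x$.

\subsection{}\label{edges}

We evaluate \eqref{Z} by localization with respect to $T$, as in \cite{Kon}. In infinite type this is the definition of the integral. The fixed loci are finitely many finite quotients of products of spaces $\overline M_{0,N}$. Their normal bundle is the moving part of
$$\chi(C,f^*TX(-p))+\text{Def}(C,p)-\text{Aut}(C,p)$$
On a fixed locus, $\chi(C,f^*E(-p))$ is the sum of the classes $\chi(C_e,f^*E(-p_e))$. Here $C_e$ runs over the non-contracted components, and $p_e\in C_e$ is the point nearest to $p$. If $C_e$ is the $r$-fold cover of $\Sigma_\alpha$ with $f(p_e)=o$, then $\chi(C_e,f^*L_\gamma(-p_e))$ has the weights
\begin{equation}\label{weights}
-a_\gamma+j\,a_\alpha/r,\qquad1\leq j\leq r\alpha_\gamma
\end{equation}
When $\alpha_\gamma<0$, this means the weights with $r\alpha_\gamma<j\leq0$, taken with multiplicity $-1$. \\

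The contributions of $\gamma$ and $s_\alpha\gamma$ cancel each other, and we omit such pairs. In particular the imaginary weights of $TX$ drop out. What remains is a finite sum over $\gamma\in S\setminus R_J$ and the doubles of these roots. Here $S$ is any finite set such that
\begin{equation}\label{S}
R_0^+\cap R_J\subset S\subset R_0^+,\qquad R_0^+\setminus S\text{ is }s_\alpha\text{-stable}
\end{equation}
Such sets exist, and can be taken arbitrarily large. Counting factors shows that the coefficients of $Z_J$ are homogeneous of degree $0$ in $(a,\mu,x)$. They are thus rational functions of $(\lambda,k)$.

\section{The Recursion for $Z_J$}\label{recursion}

\subsection{}

For $\alpha\in R_0^+\setminus R_J$ and $r\geq1$, choose $S$ as in \eqref{S} and put
\begin{equation}\label{C}
C^J_{\alpha,r}(\lambda)=\prod_{\gamma\in S\setminus R_J}\frac{\cc_\gamma(\lambda-r\alpha)}{\cc_\gamma(\lambda)}
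\end{equation}
This function has a simple pole along $H_{r\alpha}=\{\lambda_\alpha=r\}$. On that hyperplane $\lambda-r\alpha=s_\alpha\lambda$, so the residue does not depend on $S$.

\begin{definition}\label{recursive}
Let $Z=1+\sum_{\beta\neq0}Z_\beta e^{-\beta}$ be a series indexed like $Z_J$, with coefficients rational in $(\lambda,k)$. View the coefficients as elements of $\BF(x)$. We call $Z$ \emph{recursive} if:
\begin{enumerate}
\item $Z_\beta=O(x^{-2})$ as $x\to\infty$, for all $\beta\neq0$;
\item $x\log Z$ is regular at $x=0$;
\item all poles with $x\neq0,\infty$ are among the points $x=a_\alpha/r$, where $\alpha\in R_0^+\setminus R_J$ and $r\geq1$, and $Z(\lambda)-C^J_{\alpha,r}(\lambda)e^{-r\alpha}Z(s_\alpha\lambda)$ is regular at $x=a_\alpha/r$.
\end{enumerate}
\end{definition}

Note that $Z(s_\alpha\lambda)$ is itself regular at $x=a_\alpha/r$, because $s_\alpha\gamma\neq\alpha$ for positive $\gamma$.

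\begin{lemma}\label{unique}
There is at most one recursive series.
\end{lemma}

\begin{proof}
Take two such series, and a minimal $\beta$ at which they differ. By (3), the difference of their coefficients at $\beta$ has no pole with $x\neq0,\infty$. It equals the difference of the coefficients of their logarithms, so by (2) it has at most a simple pole at $0$. By (1) it vanishes.
\end{proof}

\subsection{}

\begin{proposition}\label{Z recursive}
The series $Z_J$ is recursive.
\end{proposition}

\begin{proof}
Property (1) is clear from \eqref{Z}. If $p$ lies on a contracted component, then $\psi$ is nilpotent, and the fixed locus contributes a polynomial in $1/x$.

Otherwise $p$ lies on an $r$-fold cover $C_e$ of some $\Sigma_\alpha$, and $\psi=a_\alpha/r$. Let $p'$ be the other fixed point of $C_e$. The rest $C'$ of the curve is either empty or an arbitrary fixed stable map based at $s_\alpha o$. Let $e'$ be the product of the nonzero weights of $\chi(C_e,f^*TX(-p))$, and $\Omega_e$ the factor of $\Omega$ coming from $C_e$.

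If $C'$ is nonempty, the Euler class of the normal bundle is the product of $e'$, the Euler class for $C'$, and the weight $a_\alpha/r-\psi'$ of smoothing the node. If $C'$ is empty, it is $e'$ divided by the weight $a_\alpha/r$ of the vector field moving $p'$. The deck transformations give a factor $1/r$. So these loci contribute
\begin{equation}\label{edge term}
\frac{e^{-r\alpha}}{x(rx-a_\alpha)}\cdot\frac{\Omega_e}{e'}\cdot\big(xZ_J(s_\alpha\lambda)\big)\Big|_{x=a_\alpha/r}
\end{equation}
At $x=a_\alpha/r$ the weights \eqref{weights} are $-x(\lambda_\gamma-j)$. The one missing from $e'$ has $\gamma=\alpha$ and $j=r$, and its place is taken by $rx-a_\alpha=-x(\lambda_\alpha-r)$. Since $\prod_{j=1}^d(t-j)=\Gamma(t)/\Gamma(t-d)$, the expression $\Omega_e/((rx-a_\alpha)e')$ has the same residue as \eqref{C}. This proves (3).

Write $x$ times the sum of all the terms \eqref{edge term} as $\mathbf t(x)=\sum_jb_j/(x+v_j^{-1})$. Here $j=(\alpha,r)$, $v_j=-r/a_\alpha$, and $b_j$ is a series over $\BF$ divisible by $e^{-r\alpha}$. In the remaining fixed loci, $N\geq2$ curves of the kind just considered are attached to a contracted curve through $p$. Therefore
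$$xZ_J=x+\mathbf t(x)+\sum_{N\geq2}\frac1{N!}\int_{\overline M_{0,N+1}}\frac{\mathbf t(-\psi_1)\cdots\mathbf t(-\psi_N)}{x-\psi_0}$$
The integral of $\prod\psi_l^{d_l}$ is the multinomial coefficient $\binom{N-2}{d_0,\dots,d_N}$. With $s=1/x$, this gives
$$Z_J=s^2\sum_{N\geq0}\frac1{N!}\sum_{j_1,\dots,j_N}\Big(\prod_lb_{j_l}v_{j_l}\Big)\Big(s+\sum_lv_{j_l}\Big)^{N-2}$$
Let $\eta$ be the series over $\BF$ defined by $\eta=\sum_jb_jv_je^{v_j\eta}$. By Lagrange inversion, the double sum above with exponent $N-1$ in place of $N-2$ equals $e^{s\eta}/s$. Substituting $s^2=s(s+\sum v_{j_l})-s\sum v_{j_l}$, we obtain
$$Z_J=e^{\eta/x}\Big(1-\sum_j\frac{b_jv_j^2e^{v_j\eta}}{1+v_jx}\Big)$$
which proves (2).
\end{proof}

\section{The Operators $B^J$}\label{operators}

\subsection{}

Fix $i\in I$. The \emph{$i$-components} of a series or an operator are its homogeneous parts for the grading by $Q/\BZ\alpha_i$. Let $\CA_i$ be the algebra generated over $\BC[k]$ by $\CH_i$, $y_i$, and the operators $e^\xi$ and $\partial_\xi$ with $(\xi,\alpha_i)=0$.

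\begin{lemma}\label{adapted}
Every $i$-component of $\CH$ lies in $\CA_i$.
\end{lemma}

\begin{proof}
Let $\alpha_i$ have type I or II. The $s_i$-invariant elements of $\BC[Q]$ are polynomials in $y_i$ and the $e^\xi$. The anti-invariant ones are such polynomials times $e^{\nu_i}-e^{-\nu_i}$. Moreover, $[\CH_i,y_i]$ equals $2(e^{\nu_i}-e^{-\nu_i})\partial_{\nu_i}$ plus a polynomial in $y_i$. So $\CA_i$ contains every $s_i$-invariant operator of order at most $1$ with coefficients in $\BC[Q]$. This settles case (H), because $s_i$ permutes the positive roots not proportional to $\alpha_i$.

In case (P), put $\pi_j=(1-u_j^{-1})(1-qu_j)/(1-q)$. Let first $0<i<n$, and $\sigma=k_0(u_i+u_{i+1})/(u_i-u_{i+1})$. The only terms of \eqref{P} still to be considered are $\pi_i(D_i^2+\sigma D_i)+\pi_{i+1}(D_{i+1}^2-\sigma D_{i+1})$. Their sum is
$$\frac{\pi_i+\pi_{i+1}}2\big(D_i^2+D_{i+1}^2+\sigma(D_i-D_{i+1})\big)+\frac{\pi_i-\pi_{i+1}}2(D_i-D_{i+1}+\sigma)(D_i+D_{i+1})$$
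The first bracket differs from $\CH_i$ by a polynomial in the $\partial_\xi$. The second summand is an invariant first order operator without poles, times $D_i+D_{i+1}$. So both summands have their $i$-components in $\CA_i$.

Let $i=n$, $u=u_n$ and $D=D_n$. Up to a polynomial in the $\partial_\xi$, the operator $\CH_n$ is $\CG=(1-u^{-1})(D^2-2gD)+u^{-1}M_n$. The commutator $[\CG,u]$ shows that $(u-1)D\in\CA_n$. The $n$-th expression in braces in \eqref{P} is
$$(1-qu)\CG+(u-1)\Big(2k_0\sum_{j<n}\frac{1-qu}{u-u_j}D+qN_n\Big)$$
Its $n$-components lie in $\CA_n$. The other terms of \eqref{P} involve neither $D$ nor negative powers of $u$.

Let $i=0$, $u=u_1$, $D=D_1$ and $v=e^{\alpha_0}=1/(qu)$. Since $q\partial_q-D$ is one of the $\partial_\xi$, the algebra $\CA_0$ contains $\CG'=(1-qu)(D^2+2gD)-2\kappa D+quN_1$. The commutator $[\CG',v]$ shows that $(v-1)D\in\CA_0$. The first expression in braces, minus $2\kappa(1-q)D$, is
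$$(1-qv)\CG'+q(v-1)\Big(2k_0\sum_{j>1}\frac{(1-qv)u_j}{1-qvu_j}D+M_1-2\kappa D\Big)$$
Its $0$-components lie in $\CA_0$. What is left of \eqref{P} consists of $-2\kappa(q\partial_q-D)$ and of terms which involve neither $D$ nor negative powers of $v$.
\end{proof}

\subsection{}

Call a hyperplane in the space of $(\lambda,k)$ an \emph{$\alpha$-wall} if its equation involves only $\lambda_\alpha$ and $k$. Let $\CO_i$ be the ring of $s_i$-invariant meromorphic functions of $(\lambda,k)$ with no pole along any $\alpha_i$-wall. Put $\sT_\beta F(\lambda)=F(\lambda-\beta)$. Let $\DD_i$ be the algebra of finite sums $\sum d_\beta\sT_\beta$, with meromorphic coefficients, which commute with $s_i$ and preserve $\CO_i$.

\begin{lemma}\label{bispectral}
For each $D\in\CA_i$ there is $\widehat D\in\DD_i$ such that $D\varphi^i_\lambda=\widehat D\varphi^i_\lambda$.
\end{lemma}

\begin{proof}
It suffices to treat the generators. To $\CH_i$, $\partial_\xi$ and $e^\xi$ correspond $\sE$, $(\xi,\lambda-\rho)$ and $\sT_{-\xi}$. To $y_i$ corresponds the operator of Lemma~\ref{rank one}(a), which commutes with $s_i$. The function $\tau$ has a simple pole at $t=0$, and in types II and III one more at $t=-1$. For $F\in\CO_i$, the difference $F(\lambda+\alpha_i)-F(\lambda)$ vanishes at $t=-1$. So the only $\alpha_i$-wall on which $\widehat y_iF$ could have a pole is $t=0$, and the pole would be simple. An even function of $t$ has no such pole.
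\end{proof}

\subsection{}

By triangularity, there are unique rational functions $B^J_\beta$ such that
\begin{equation}\label{def B}
\cc_J(\lambda)\Psi_\lambda=\sum_{\beta\in Q^+}B^J_\beta(\lambda)\,\varphi^J_{\lambda-\beta}
\end{equation}
We have $B^J_0=1$, and $B^J_\beta=0$ for all other $\beta\in Q_J$. We set $B^J_\beta=0$ for $\beta\notin Q^+$, and $B^J=\sum_\beta B^J_\beta\sT_\beta$.

\begin{proposition}\label{B in D}
For $i\in J$, every $i$-component of $B^J$ lies in $\DD_i$.
\end{proposition}

\begin{proof}
Let first $J=\{i\}$. By Lemmas~\ref{adapted} and \ref{bispectral}, $(\CH-\CH_i)\varphi^i_\lambda=K\varphi^i_\lambda$, where the $i$-components of $K$ have positive degree and lie in $\DD_i$. The eigenvalue equation becomes $[\sE,B^i]=B^iK$, and $[\sE,\sT_\beta]=\ell_\beta\sT_\beta$. By induction on the degree, it suffices to show the following: if $D=\sum d_\beta\sT_\beta\in\DD_i$ is homogeneous of nonzero degree, then $D'=\sum\ell_\beta^{-1}d_\beta\sT_\beta\in\DD_i$.

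The support of $D$ is finite and $s_i$-stable. So the product $\Pi(\zeta)=\prod(\zeta-\ell_\beta)$ over this support has coefficients in $\CO_i$. None of these $H_\beta$ is an $\alpha_i$-wall, so $\Pi(0)$ is a unit of $\CO_i$. Now $D'$ is obtained by applying to $D$ the polynomial $(1-\Pi(\zeta)/\Pi(0))/\zeta$ in the operator $\zeta=[\sE,\cdot]$. Hence $D'\in\DD_i$.

For general $J$, let $B'$ be the part of $B^i$ with $\beta\in Q_J$, so that $\cc_i\Phi^J=B'\varphi^i$. The function $h=\cc_J/\cc_i$ is a unit of $\CO_i$, because $s_i$ permutes the roots in $R_0^+\cap R_J$ other than $\alpha_i$. The claim follows from $B^J=hB^i(B')^{-1}h^{-1}$.
\end{proof}

In particular
\begin{equation}\label{equivariance}
B^J_{w\beta}(w\lambda)=B^J_\beta(\lambda),\qquad w\in W_J
\end{equation}
By Section~\ref{roots}, each class of $Q/Q_J$ contains finitely many $\beta$ with $B^J_\beta\neq0$. So we may define
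\begin{equation}\label{def tZ}
\tZ_J=\sum_{\beta\in Q^+}B^J_\beta(\lambda)\,e^{-\beta}\Big|_{e^{\alpha_j}=1\text{ for }j\in J}
\end{equation}
Applying Proposition~\ref{B in D} to the function $1\in\CO_i$ shows that the coefficients of $\tZ_J$ lie in $\CO_i$ for all $i\in J$. Every root of $R_0\cap R_J$ is $W_J$-conjugate to a simple one, and we conclude:

\begin{corollary}\label{no walls}
The coefficients of $\tZ_J$ have no poles along $\gamma$-walls with $\gamma\in R_J$.
\end{corollary}

\section{Poles and Growth of the Eigenfunction}\label{poles}

\subsection{}

We begin with property (3) of Definition~\ref{recursive}.

\begin{proposition}\label{residues}
The coefficients of $\Psi_\lambda$ have poles only along $\kappa=0$ and along the $H_{r\alpha}$, with $\alpha\in R_0^+$ and $r\geq1$. The series $\Psi_\lambda-C^\emptyset_{\alpha,r}(\lambda)\Psi_{\lambda-r\alpha}$ is regular along $H_{r\alpha}$.
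\end{proposition}

\begin{proof}
By \eqref{rec A}, the poles lie on the $H_\beta$. For $\beta\in\BN\delta$ this is the hyperplane $\kappa=0$. Let $(\beta,\beta)>0$. Then $H_\beta\neq H_\gamma$ for all $\gamma\neq\beta$, so the pole along $H_\beta$ is at most simple. The restriction of $\ell_\beta\Psi_\lambda$ to $H_\beta$ is an eigenfunction with exponents in $\lambda-\rho-\beta-Q^+$. On $H_\beta$ we have $\ell_\gamma(\lambda-\beta)=\ell_{\beta+\gamma}(\lambda)\not\equiv0$ for $\gamma>0$. So this restriction equals $\res_\beta(\lambda)\Psi_{\lambda-\beta}$, where $\res_\beta=(\ell_\beta A_\beta)|_{H_\beta}$. It remains to compute $\res_\beta$.

Suppose $\beta\notin\BZ\alpha_i$. Then $H_\beta$ is not an $\alpha_i$-wall, so \eqref{def B} gives
$$(\ell_\beta B^i_\beta)|_{H_\beta}=\res_\beta(\lambda)\,\cc_i(\lambda)/\cc_i(\lambda-\beta)$$
By \eqref{equivariance}, it follows that
\begin{equation}\label{reflect}
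\res_\beta(\lambda)\frac{\cc_i(\lambda)}{\cc_i(\lambda-\beta)}=\res_{s_i\beta}(s_i\lambda)\frac{\cc_i(s_i\lambda)}{\cc_i(s_i\lambda-s_i\beta)}
\end{equation}
where the right hand side is $0$ if $s_i\beta\notin Q^+$.

Since $(\beta,\beta)>0$, some $s_i$ lowers the height of $\beta$. By induction, $\res_\beta=0$ unless $\beta=r\alpha$ with $\alpha\in R_0^+$. The functions $(\ell_{r\alpha}C^\emptyset_{\alpha,r})|_{H_{r\alpha}}$ also satisfy \eqref{reflect}. To see this, use a set $S\ni\alpha_i$ for $\alpha$, and the set $s_i(S\setminus\{\alpha_i\})\cup\{\alpha_i\}$ for $s_i\alpha$. These functions equal $\res_{r\alpha}$ for simple $\alpha$ by Lemma~\ref{rank one}(b), and hence for all $\alpha$.
\end{proof}

\begin{corollary}\label{prop 3}
The series $\tZ_J$ has property \emph{(3)}.
\end{corollary}

\begin{proof}
The poles of $\Phi^J_{\lambda-\beta}$, and the zeros and poles of $\cc_J(\lambda-\beta)/\cc_J(\lambda)$, lie on $\gamma$-walls with $\gamma\in R_J$. By Proposition~\ref{residues} and Corollary~\ref{no walls}, $\tZ_J$ has poles only along $\kappa=0$ and along the $H_{r\alpha}$ with $\alpha\notin R_J$. The first of these gives no pole with $x\neq0,\infty$. Expanding the last statement of Proposition~\ref{residues} as in \eqref{def B}, we find that
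$$B^J_\beta(\lambda)-C^J_{\alpha,r}(\lambda)B^J_{\beta-r\alpha}(\lambda-r\alpha)$$
is regular along $H_{r\alpha}$. Now sum over $\beta$, and recall that $\lambda-r\alpha=s_\alpha\lambda$ on this hyperplane.
\end{proof}

\subsection{}

Property (2) is a WKB estimate.

\begin{lemma}\label{wkb}
Let $h_\gamma$, for $\gamma>0$, be rational functions of $(\lambda,k)$ such that $x^2h_\gamma$ is regular at $x=0$. Define $F=\sum F_\beta e^{-\beta}$ by
$$F_0=1,\qquad\ell_\beta F_\beta=\sum_{\gamma>0}h_\gamma(\lambda-\beta+\gamma)F_{\beta-\gamma}$$
Then $x\log F$ is regular at $x=0$.
\end{lemma}

\begin{proof}
Let $\theta e^{-\beta}=\beta e^{-\beta}$, and write $x^2h_\gamma=\tilde h_\gamma(a,\mu,x)$. The recursion says that
$$\big(2(a,x\theta)-(x\theta,x\theta)\big)F=\sum_{\gamma>0}e^{-\gamma}\,\tilde h_\gamma(a-x\theta,\mu,x)F$$
where the right hand side is expanded in powers of $x$. Put $F=e^{\phi/x}$ and divide by $F$. For any monomial $\mathbf m$ in the components of $x\theta$, the series $F^{-1}\mathbf mF$ is a polynomial in $x$ and the derivatives of $\phi$. So the coefficient of $e^{-\beta}$ expresses $(2(a,\beta)-x(\beta,\beta))\phi_\beta$ as an $x$-adically convergent sum of polynomials over $\BF[[x]]$ in the $\phi_\gamma$ with $\gamma<\beta$. Since $(a,\beta)\neq0$ in $\BF$, induction gives $\phi_\beta\in\BF[[x]]$.
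\end{proof}

\begin{corollary}\label{prop 2}
The series $\tZ_J$ has property \emph{(2)}.
\end{corollary}

\begin{proof}
By Lemma~\ref{wkb} and \eqref{rec A}, $\Phi^J_\lambda=e^{\lambda-\rho}e^{\phi(a)/x}$ with $\phi$ regular at $x=0$. Hence the series
$$\frac{x^2(\CH-\CH_J)\varphi^J_\lambda}{\varphi^J_\lambda}\qquad\text{and}\qquad\frac{e^\gamma\varphi^J_{\lambda-\gamma}}{\varphi^J_\lambda}=\frac{\cc_J(\lambda-\gamma)}{\cc_J(\lambda)}\,e^{(\phi(a-x\gamma)-\phi(a))/x}$$
are regular at $x=0$, and the second is invertible there. By triangularity, $(\CH-\CH_J)\varphi^J_\lambda=\sum_{\gamma>0}h_\gamma(\lambda)\varphi^J_{\lambda-\gamma}$ with $x^2h_\gamma$ regular at $x=0$. Applying $\CH$ to \eqref{def B} shows that the $B^J_\beta$ satisfy the recursion of Lemma~\ref{wkb} for these $h_\gamma$. Finally, the specialization in \eqref{def tZ} commutes with the logarithm.
\end{proof}

\subsection{}

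In this subsection $x\to\infty$, so that $\lambda$ and $k$ are $O(x^{-1})$. Estimates for series are meant coefficientwise.

\begin{proposition}\label{infinity}
We have $A_\beta=O(x^{-2})$ for all $\beta\neq0$.
\end{proposition}

\begin{proof}
We use induction on $\beta$. Since $P_\beta(\lambda-\rho)=O(x^{-2})$, the right hand side of \eqref{rec A} is $O(x^{-2})$. This suffices unless $\beta=l\delta$, in which case $\ell_\beta=2l\kappa$ and we need one more power of $x$.

In case (H), every $P_\gamma$ contains a factor $k_\alpha$, and $P_{l\delta}=0$. So the right hand side is $O(x^{-3})$, as required.

In case (P), write $e^{\rho-\lambda}(\CH-\sE)e^{\lambda-\rho}=\CH^{(0)}+\CH^{(1)}+\CH^{(2)}$, with $\CH^{(j)}$ homogeneous of degree $j$ in $(\lambda,k)$. Then $\CH^{(0)}=\sum\pi_iD_i^2$, with $\pi_i$ as in Lemma~\ref{adapted}. Further, $\CH^{(1)}$ is a vector field and $\CH^{(2)}$ is a function without constant term.

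Let $\langle F\rangle$ be the part of $F\prod_i\pi_i^{-1}$ which involves only $q$. Clearly $\langle\CH^{(0)}F\rangle=0$ for all $F$. From $\pi_i^{-1}=1+\sum_{d\geq1}(u_i^{-d}+q^du_i^d)$ we get
$$\langle1\rangle=\langle\pi_i\rangle=1,\qquad\Big\langle\pi_i\frac{u_i+u_j}{u_i-u_j}\Big\rangle=\operatorname{sgn}(j-i),\qquad\langle u_i^{-1}-q\rangle=\langle q(u_i-1)\rangle=0$$
In each case the result is the constant term of the argument. By \eqref{P}, it follows that $\langle\CH^{(2)}\rangle=0$. The coefficient of $q^l$ in the equation $\langle(\CH^{(1)}+\CH^{(2)})\sum A_\gamma e^{-\gamma}\rangle=0$ now reads $-2l\kappa A_{l\delta}+O(x^{-3})=0$.
\end{proof}

\begin{corollary}\label{prop 1}
The series $\tZ_J$ has property \emph{(1)}.
\end{corollary}

\begin{proof}
We first show that $\Phi^J_\nu=O(1)$ for $\nu\in\lambda+Q$. Put $\Theta_\nu=e^{\nu-\rho}$ in case (H). In case (P) put
$$\Theta_\nu=e^{\nu-\rho}\prod_\alpha{}_2F_1\big(-\tfrac{\nu_\alpha}2,-\tfrac{\nu_\alpha}2;1-\nu_\alpha;e^{-\alpha}\big)$$
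where $\alpha$ runs over the short positive roots of $R_J$, which are mutually orthogonal. This series is $O(1)$. Indeed, $\nu_\alpha$ tends to an even integer, and whenever $(1-\nu_\alpha)_d$ tends to $0$, so does $(-\nu_\alpha/2)_d$. Moreover $e^\rho\Theta_\nu$ is an eigenfunction of $\Delta-\sum e^{-\alpha}\partial_\alpha^2$, which agrees with $\CH_J$ up to $O(x^{-1})$.

So in both cases $(\CH_J-\sE(\nu))\Theta_\nu=O(x^{-1})$. Compute $\Phi^J_\nu$ recursively in the basis $\Theta_{\nu-\gamma}$. Each step multiplies by $O(x^{-1})$ and by some $\ell_\gamma(\nu)^{-1}=O(x)$. This proves that $\Phi^J_\nu=O(1)$.

By Proposition~\ref{infinity}, $\Psi_\lambda-\Phi^J_\lambda=O(x^{-2})$. Hence its coefficients in the basis $\Phi^J_{\lambda-\beta}$ are $O(x^{-2})$. To get $B^J_\beta$ we multiply them by $\cc_J(\lambda)/\cc_J(\lambda-\beta)$. This ratio is $O(1)$: in each of the three types, its numerator has at least as many linear factors tending to $0$ as its denominator.
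\end{proof}

\section{The generating function $Z_J$ and the hamiltonians}\label{final}

\subsection{}

By Corollaries~\ref{prop 3}, \ref{prop 2} and \ref{prop 1}, the series $\tZ_J$ is recursive. So is $Z_J$, by Proposition~\ref{Z recursive}. Lemma~\ref{unique} gives:

\begin{theorem}\label{thm equal}
In cases \emph{(H)} and \emph{(P)}, and for every $J$, we have $Z_J=\tZ_J$ with $\lambda=a/x$. In particular
$$\CH\big(e^{\lambda-\rho}Z_\emptyset\big)=\sE(\lambda)\,e^{\lambda-\rho}Z_\emptyset$$
In case \emph{(P)}, this is the quantum Calogero--Painlev\'e VI equation for the operator \eqref{P}.
\end{theorem}

By the proof of Corollary~\ref{prop 3}, the coefficients of $Z_J$ are polynomials in $k$. So the theorem holds for all complex values of the couplings.

\subsection{}

We now make the answer explicit in case (H). In affine type, put
$$U_l=\sum k_\alpha k_{\alpha'}(\alpha,\alpha')$$
where the sum is over $\alpha,\alpha'\in R^+$ and $j,j'\geq1$ with $j\alpha+j'\alpha'=l\delta$. \\

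Let $\fh^J\subset\fh$ be the fixed locus of $W_J$. We need one result about the Heckman--Opdam hypergeometric function of the finite root system $R_J$ (\cite[Part I]{HS}, \cite{O}). For generic $\nu$ and $k$, the sum
\begin{equation}\label{HO}
\cc_J(\rho)^{-1}\sum_{w\in W_J}\varphi^J_{w\nu}
\end{equation}
converges in the positive chamber of $R_J$, continues to a $W_J$-invariant holomorphic function near $\fh^J$, and equals $e^{\nu-\rho}$ on $\fh^J$.

\begin{theorem}\label{thm main}
Let $R$ be any finite or affine root system, and $\lambda=a/x$.

\emph{(a)} Formula \eqref{main} holds, where $Y_\lambda$ is the eigenfunction of \eqref{L}.

\emph{(b)} For any $J$ and generic $\lambda,k$, consider the eigenfunction
$$F^J_\lambda=\sum_{w\in W_J}\frac{\cc_J(w\lambda)}{\cc_J(\rho)}\Psi_{w\lambda}$$
of \eqref{H}. Each of its homogeneous parts for the grading by $Q/Q_J$ continues to a $W_J$-invariant holomorphic function near $\fh^J$, and
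$$Z_J=\big(e^{\rho-\lambda}F^J_\lambda\big)\big|_{\fh^J}$$
\end{theorem}

\begin{proof}
(a) Let $\omega=e^\rho\prod_{\alpha\in R^+}(1-e^{-\alpha})^{k_\alpha}$. Then $\omega\CH\omega^{-1}=\Delta-\Delta(\omega)/\omega$. Put $U=\Delta(\omega)/\omega-(\rho,\rho)-V$, a series without constant term.

Given $i$, write $\omega=\omega_i\omega'$, where $\omega_i$ is the product of $(e^{\alpha/2}-e^{-\alpha/2})^{k_\alpha}$ over $\alpha\in\{\alpha_i,2\alpha_i\}$. Then $\omega'$ is $s_i$-invariant, and
$$\frac{\Delta(\omega)}\omega=\frac{\Delta(\omega_i)}{\omega_i}+2(\nabla\log\omega_i,\nabla\log\omega')+\frac{\Delta(\omega')}{\omega'}$$
The first summand is a constant plus the terms of $V$ for $\alpha_i$ and $2\alpha_i$. In the second, the poles of $\nabla\log\omega_i$ cancel, because the anti-invariant series $\partial_{\alpha_i}\log\omega'$ is divisible by $e^{\nu_i}-e^{-\nu_i}$. So the $i$-components of $U$ are $s_i$-invariant elements of $\BC[k][Q]$.

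Thus the support of $U$ is a $W$-stable subset of $Q^+$. An element of minimal height in a $W$-orbit of this support has $(\beta,\alpha_i)\leq0$ for all $i$, so it lies in $\BN\delta$. Hence $U=0$ in finite type. In affine type, powers of $q$ arise only from $(\nabla\log\omega,\nabla\log\omega)$, and $U=\sum U_lq^l$.

We have shown that $(L-U)\,\omega\Psi_\lambda=(\lambda,\lambda)\,\omega\Psi_\lambda$. On series with exponents in $\lambda+Q$ we have $[L,q^l]=-2l\kappa q^l$. Therefore $\omega\Psi_\lambda=Y_\lambda\exp(-\sum U_lq^l/2l\kappa)$, and (a) follows from Theorem~\ref{thm equal}.

(b) By \eqref{def B} and \eqref{equivariance},
$$F^J_\lambda=\sum_\beta B^J_\beta(\lambda)\cdot\cc_J(\rho)^{-1}\sum_{w\in W_J}\varphi^J_{w(\lambda-\beta)}$$
Each homogeneous part is a finite combination of functions \eqref{HO}. Restricting to $\fh^J$ gives $e^{\lambda-\rho}\tZ_J$, and we apply Theorem~\ref{thm equal}.
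\end{proof}

\subsection{}

In affine type, the limit $\kappa\to0$ gives the stationary elliptic systems. The argument is that of Braverman and Etingof \cite{BE} for the Toda system. It applies in particular to $J=\{1,\dots,n\}$ in case (P), which is the gauge theory without a surface defect.

\begin{corollary}\label{stationary}
Let $R$ be affine. In cases \emph{(H)} and \emph{(P)}, the limit $\CW=\lim_{\kappa\to0}\kappa\log Z_J$ exists, is a series in $q$ alone, and does not depend on $J$. At $\kappa=0$ the operator $\CH$ commutes with $q$, and has an eigenfunction with highest term $e^{\lambda-\rho}$ and eigenvalue $\sE(\lambda)+2q\partial_q\CW$.
\end{corollary}

\begin{proof}
Write $\Psi_\lambda=A(q)\Psi'$, where $A(q)=\sum A_{l\delta}q^l$. Then $\CH\Psi'=(\sE+\epsilon)\Psi'$ with $\epsilon=2\kappa\,q\partial_q\log A$. The coefficients of $\Psi'$ in the degrees $l\delta$, $l>0$, vanish. So this equation determines $\Psi'$ and $\epsilon$ recursively, and one only divides by $\ell_\beta$ with $\beta\notin\BN\delta$. Hence both are regular along $\kappa=0$. Since $q\varphi^J_\nu=\varphi^J_{\nu-\delta}$, Theorem~\ref{thm equal} shows that $Z_J/A(q)$ is regular there as well. All the claims follow, with $\CW=\lim\kappa\log A$.
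\end{proof}

\subsection{}

We end by showing that no other Cartan matrix admits a formula like \eqref{main}.

\begin{theorem}\label{converse}
Take any indecomposable symmetrizable generalized Cartan matrix. Let $R=R_0$, and let all multiplicities equal one indeterminate $k$. The following are equivalent:
\begin{enumerate}
\item[(a)] There are series $\omega=1+\sum_{\beta>0}\omega_\beta e^{-\beta}$ and $V=\sum_{\beta>0}V_\beta e^{-\beta}$ over $\BC(k)$ such that $\omega\,e^\lambda Z_\emptyset$ is an eigenfunction of $\Delta-V$.
\item[(b)] The Cartan matrix is of finite or affine type.
\end{enumerate}
\end{theorem}

\begin{proof}
The proof of Theorem~\ref{thm main}(a) shows that (b) implies (a), with $U$ added to the potential. Now assume (a) and put $Y=\omega Z_\emptyset$, so that
\begin{equation}\label{schrodinger}
-\ell_\beta Y_\beta=\sum_{\gamma>0}V_\gamma Y_{\beta-\gamma}
\end{equation}
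The contribution of a fixed locus to $Z_\emptyset$ is regular at $k=0$. It has one factor $k$ for each non-contracted component, coming from the zero weight in \eqref{weights}. So \eqref{edge term} gives
$$Z_\emptyset=1+k\sum_{\alpha,r}\frac{\lambda_\alpha}{r(\lambda_\alpha-r)}e^{-r\alpha}+O(k^2)$$
Equation \eqref{schrodinger} expresses $\ell_\beta\omega_\beta+V_\beta$ through $Z_\emptyset$ and lower coefficients. As $\ell_\beta$ is not constant in $\lambda$, this determines $\omega$ and $V$, and shows that they are regular at $k=0$. We find
$$V_\beta=-kv_\beta+O(k^2),\qquad Y_\beta=kv_\beta/\ell_\beta+O(k^2)\qquad(\beta>0)$$
where $v_{r\alpha}=r(\alpha,\alpha)$ for $\alpha\in R^+$, and $v_\beta=0$ for all other $\beta$.

Let $\beta\in Q^+$ have $(\beta,\beta)<0$. By Section~\ref{edges} and \eqref{edge term}, the Taylor coefficients of $Y_\beta$ in $k$ have poles only along the $H_{r\alpha}$ and along hyperplanes through the origin. So they have no pole along $H_\beta$. The coefficient of $k^2$ in \eqref{schrodinger} then shows that
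\begin{equation}\label{sum}
\sum_{\gamma+\gamma'=\beta}\frac{v_\gamma v_{\gamma'}}{\ell_\gamma}
\end{equation}
is constant on $H_\beta$. In each nonzero term, $\gamma$ and $\gamma'$ have positive norm. So $\gamma$ is not proportional to $\beta$, and \eqref{sum} tends to $0$ at infinity in a generic direction of $H_\beta$. At the point $\lambda=\beta/2$ of $H_\beta$ we have $\ell_\gamma=(\gamma,\gamma')<0$, so each nonzero term is negative. Hence there are no nonzero terms. In particular, no sum of two positive real roots has negative norm.

Apply this to $\alpha+\alpha_i$ and $s_i\alpha+\alpha_i$, for $\alpha\in R^+\setminus\{\alpha_i\}$. It follows that the numbers $(\alpha,\alpha_i)$, for $\alpha\in R$, are bounded. So $R$ has a finite image modulo the radical of the form on $Q$, and $W$ acts on this quotient through a finite group. Therefore $W$ preserves a nonzero positive semidefinite form on $Q$. By indecomposability, every invariant form on $Q$ is proportional to $(\cdot,\cdot)$. So $(\cdot,\cdot)$ is positive semidefinite on $Q$, which is (b) by \cite[Chapter 4]{Ka}.
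\end{proof}

\end{document}
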